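# Trace field degree and systole of hyperbolic 3-manifolds of bounded volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jeon proved that only finitely many hyperbolic 3-manifolds have bounded volume and trace field degree. We give a sharp quantitative form of this theorem: if the volume is at most $V$, the degree is at least $c(V)\,\mathrm{sys}^{-1/2}$. Equivalently, for any number of cusps, the degree of a long Dehn filling grows at least linearly in its longest slope. This had been obtained for one cusp, assuming Lehmer's conjecture. We also determine the degree of every long filling up to a logarithmic factor. The proofs use a mean square version of Dimitrov's theorem and the Neumann–Zagier symplectic relation.

## 1. Introduction

All hyperbolic 3-manifolds here are orientable, complete and of finite volume. We write $d(M)$ for the degree of the trace field of $M$, and $\mathrm{sys}(M)$ for the length of its shortest closed geodesic. Our starting point is the following question.

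**Question 1.** Among manifolds of bounded volume, how fast must $d(M)$ grow as $\mathrm{sys}(M)\to0$?

Let $M_s$ be obtained by filling $k$ cusps of $M$ along $s=(s_1,\dots,s_k)$, where each $s_i=(p_i,q_i)\in\mathbb Z^2$ is primitive. We call $s$ *long* if every $|s_i|$ exceeds a suitable constant depending on $M$. The Jørgensen–Thurston theory turns Question 1 into a question about these fillings.

**Question 2.** How does $d(M_s)$ grow with $s$?

Hodgson showed that $d(M_s)\to\infty$ when $M$ has one cusp. Jeon [14] extended this to two cusps with rationally independent shapes, and to more cusps under hypotheses on the deformation variety. In [15] he removed the hypotheses by bounding the heights of all Dehn filling points. That bound and Dobrowolski's theorem [9] give growth which is linear in $\max|s_i|$ apart from a logarithmic loss. For one cusp, Garoufalidis and Jeon [11] proved $d(M_s)\asymp|s|$ assuming Lehmer's conjecture. Using Dimitrov's theorem [8], they also proved it unconditionally for slopes in certain sectors.

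Our main theorem answers Question 1 without any hypothesis.

**Theorem 1.1.** *For every $V>0$ there is $c(V)>0$ such that every hyperbolic 3-manifold $M$ of volume at most $V$ satisfies*
$$d(M)\ge c(V)\,\mathrm{sys}(M)^{-1/2}.$$

We deduce it from the corresponding statement for fillings.

**Theorem 1.2.** *For every cusped hyperbolic 3-manifold $M$ there is $c>0$ such that $d(M_s)\ge c\max_i|s_i|$ for all long $s$.*

When one cusp is filled, $d(M_s)\ll|s|\asymp\mathrm{sys}(M_s)^{-1/2}$. So both theorems are optimal up to the constant, and the theorem of Garoufalidis and Jeon holds unconditionally.

When several cusps are filled, the degree is usually larger. Let $t_1,\dots,t_k$ be the holonomies of the core geodesics, that is, the exponentials of their complex lengths. Put
$$\Pi(s)=\max\Big\{\prod_{i\in I}|s_i| : (t_i)_{i\in I}\text{ is multiplicatively independent}\Big\}.$$

**Theorem 1.3.** *Given $M$, there are constants $C,\kappa$ and a finite set $\mathcal A\subset GL_2(\mathbb Q)$ such that the following hold for all long $s$.*

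(1) $C^{-1}\,\Pi(s)\,(\log\Pi(s))^{-\kappa}\le d(M_s)\le C\,\Pi(s)$.

(2) *If $(t_i)_{i\in E}$ is a minimal multiplicatively dependent family, then $s_j\in\mathcal As_i$ for all $i,j\in E$.*

*In particular, $\Pi(s)=|s_1|\cdots|s_k|$ unless $s_j\in\mathcal As_i$ for some $i\ne j$.*

The exceptions occur, for example, when an orientation-preserving isometry exchanges two cusps and preserves $s$. Jeon [16] had proved that the $t_i$ are independent when no two cusp shapes are related by a rational Möbius transformation. Part (2) needs no condition on the cusp shapes. It lets us count the manifolds in Jeon's finiteness theorem.

**Corollary 1.4.** *Fix $V\ge2.03$. For large $D$, the number of hyperbolic 3-manifolds with volume at most $V$ and $d(M)\le D$ lies between $cD^2$ and $D^2(\log D)^{C}$, where $c,C>0$ depend only on $V$.*

Our substitute for Lehmer's conjecture is the following refinement of Dimitrov's theorem. Its proof keeps his arithmetic argument and changes the capacity estimate.

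**Theorem 1.5.** *Let $\alpha\neq0$ be an algebraic integer which is not a root of unity, with conjugates $\alpha_1,\dots,\alpha_d$. Then*
$$\sum_{j=1}^d(\log^+|\alpha_j|)^2\ge\frac1{1200\,d}.$$

To apply it, we need to bound the mean square of $|s_i|\log|t_i|$ over the Galois conjugates, whereas bounded height controls only the mean absolute value. Theorem 1.3 reduces this problem to one about a plane curve of slowly growing degree. The Neumann–Zagier relation shows that the amoeba of this curve has bounded area, whatever its degree. This bounds a second moment on the curve, which we transfer to the conjugates with auxiliary polynomials.

Sections 2 and 3 contain background. Theorem 1.3 and Corollary 1.4 are proved in Section 4, and Theorems 1.1 and 1.2 in Section 5. Section 6 says what remains open. The proof of Theorem 1.5 is independent of the rest and is given in Section 7.

## 2. Background I (Hyperbolic Geometry)

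**2.1. Gluing variety.** Fix $M$ and $k$ of its cusps. Any other cusps are kept complete. Choose consistently oriented meridian-longitude pairs, so that the cusp shapes $\tau_i$ lie in the upper half-plane. Subdividing the Epstein–Penner decomposition gives an ideal triangulation with $n$ tetrahedra, some of which may be flat [22].

On $\mathbb G_m^{2k+2n}$ we use coordinates $(M_i,L_i,z_v,z'_v)$. Let $\mathcal G$ be defined by $z_v+z_v'=1$, the edge equations, the completeness equations of the other cusps, and the equations expressing the meridian and longitude holonomies $M_i,L_i$ in the shapes. Apart from $z_v+z'_v=1$, each equation sets a monomial equal to $\pm1$. Let $z^0\in\mathcal G$ be the complete structure. Near $z^0$, put $u_i=\log M_i$ and $v_i=\log L_i$.

**Theorem 2.1** ([24], [21]). *The set $\mathcal G$ is smooth at $z^0$, with local coordinates $u_1,\dots,u_k$. Moreover $v_i=u_i\tau_i(u)$, where $\tau_i(u)$ is holomorphic and $\tau_i(0)=\tau_i$.*

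Flat tetrahedra do not affect this statement. A point near $z^0$ amounts to a representation near the holonomy, with a fixed point chosen for each peripheral subgroup, up to conjugation. These data are holomorphically parametrized by $u$; see [3, Appendix B].

Let $X$ be the irreducible component of $\mathcal G$ through $z^0$. For real $p,q$ we have
$$d(pu_i+qv_i)=(p+q\tau_i)\,du_i\ \text{ at }z^0,\qquad |p+q\tau_i|\asymp|(p,q)|.\tag{2.1}$$

Write $\mathrm{Log}=(\mu_i,\lambda_i,x_v,y_v)$ for the logarithms of the absolute values of the coordinates. Taking logarithms in the monomial equations defines a linear subspace $U_0\subset\mathbb R^{2k+2n}$ containing $\mathrm{Log}\,\mathcal G$. The symplectic relation of Neumann and Zagier can be stated as follows.

**Theorem 2.2** ([21, §2], [20]). *On $U_0$ we have $\sum_v dx_v\wedge dy_v=\epsilon\sum_i d\mu_i\wedge d\lambda_i$, where $\epsilon$ is a nonzero constant.*

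**2.2. Dehn surgery.** Given $s$, put $\zeta_i=p_iu_i+q_iv_i$. If $s$ is long, the hyperbolic structure of $M_s$ comes from the unique point $P_s\in X$ near $z^0$ at which every $\zeta_i$ equals $2\pi\sqrt{-1}$. This point is algebraic, and at it
$$M_i=t_i^{-q_i},\qquad L_i=t_i^{p_i},\qquad |t_i|\ne1.$$
Note that $t_i$ is a monomial in $M_i,L_i$. As $\min|s_i|\to\infty$, we have $P_s\to z^0$. The $i$-th core has length $\asymp|s_i|^{-2}$, and the shortest geodesic is a core [24], [21].

For an algebraic point $P$, write $\deg P=[\mathbb Q(P):\mathbb Q]$.

**Lemma 2.3.** *We have $d(M_s)\asymp\deg P_s$, with constants depending only on $M$.*

*Proof.* Developing the triangulation gives the holonomy representation in $PGL_2(\mathbb Q(P_s))$. After adjoining square roots of the determinants of a fixed generating set of $\pi_1M$, we obtain all the traces.

Conversely, the representation can be defined over an extension of the trace field of degree at most two [18, §3.2]. Adjoining the chosen fixed point of each cusp costs at most a further factor two. The shapes are cross-ratios of translates of these points. $\square$

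**Theorem 2.4** (Jørgensen–Thurston; see [2, Chapter E]). *Every infinite sequence of distinct hyperbolic 3-manifolds of bounded volume has a subsequence consisting of fillings $M_s$ of one manifold $M$, along one set of cusps, with $\min|s_i|\to\infty$.*

## 3. Background II (Number Theory)

**3.1. Height.** Let $h$ be the absolute logarithmic Weil height. For $P\in\mathbb G_m^n(\overline{\mathbb Q})$, let $h(P)$ be the sum of the heights of its coordinates, and let $\operatorname{rank}P$ be the rank of the group they generate. The function $a\mapsto h(P^a)$ on $\mathbb Z^n$ extends to a seminorm on $\mathbb R^n$, bounded by $|a|\,h(P)$.

**Theorem 3.1** (Habegger [12]; see also [14, Proposition 8.6]). *Let $Y\subset\mathbb G_m^n$ be an irreducible variety over $\overline{\mathbb Q}$ of dimension $y\ge1$. There is $c(Y)>0$ with the following property. Suppose a homomorphism $\varphi:\mathbb G_m^n\to\mathbb G_m^y$, whose matrix has norm $|\varphi|$, is generically finite of degree $\Delta$ on $Y$. Then*
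$$h(\varphi(P))\ge c(Y)\,\Delta\,|\varphi|^{1-y}h(P)-C(Y,\varphi)$$
*on a dense Zariski open subset of $Y$.*

**Theorem 3.2** (Delsinne [7], extending Amoroso–David [1]). *For each $r$ there are $c,\kappa>0$ such that multiplicatively independent algebraic numbers $\alpha_1,\dots,\alpha_r$ satisfy*
$$h(\alpha_1)\cdots h(\alpha_r)\ge \frac{c}{D(\log 3D)^{\kappa}},\qquad D=[\mathbb Q^{ab}(\alpha_1,\dots,\alpha_r):\mathbb Q^{ab}].$$

In particular, the inequality holds with the degree over $\mathbb Q$ in place of $D$.

**3.2. Anomalous subvarieties.** For an irreducible $W\subset\mathbb G_m^n$, let $\langle W\rangle$ be the smallest translate of a subtorus containing $W$, and put $\operatorname{def}W=\dim\langle W\rangle-\dim W$. We call $W\subset Y$ *geodesic-optimal* if every strictly larger irreducible subvariety of $Y$ has larger defect.

**Theorem 3.3** (Poizat [23, Corollaire 3.7]; see also [4] and [17, Theorem 4.6]). *For a fixed $Y$, there are finitely many subtori such that $\langle W\rangle$ is a translate of one of them whenever $W\subset Y$ is geodesic-optimal.*

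A sequence in an irreducible variety is *generic* if each proper closed subset contains only finitely many of its terms. Every sequence of algebraic points has a subsequence which is generic in some irreducible variety over $\overline{\mathbb Q}$.

The next lemma follows by the method of Bombieri, Masser and Zannier [5], with a reduction used by Habegger and Pila [13]. We give the proof for completeness.

**Lemma 3.4.** *Let $Y\subset\mathbb G_m^n$ be irreducible over $\overline{\mathbb Q}$, of dimension $y$, and contained in no proper algebraic subgroup. In any generic sequence in $Y$ of bounded height, all but finitely many terms have rank at least $n-y$.*

*Proof.* We use induction on $y$, the case $y=0$ being clear. Suppose every term $P$ has rank less than $n-y$. Then $\Lambda=\{a\in\mathbb Z^n:P^a=1\}$ has rank $m\ge y+1$.

We first show that
$$\deg P\gg_\varepsilon(\det\Lambda)^{1-\varepsilon}.\tag{3.1}$$
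Let $\Lambda'$ be the saturation of $\Lambda$, and put $e=[\Lambda':\Lambda]$. Then $\mathbb Q(P)$ contains a root of unity of order $e$. The orthogonal projection of $\mathbb Z^n$ to $\Lambda^\perp$ has covolume $1/\det\Lambda'$. By Minkowski's second theorem, there are $n-m$ multiplicatively independent monomials in $P$ whose heights have product $\ll1/\det\Lambda'$. Theorem 3.2 now gives
$$\deg P\ge\phi(e)\,[\mathbb Q^{ab}(P):\mathbb Q^{ab}]\gg_\varepsilon(e\det\Lambda')^{1-\varepsilon},$$
which is (3.1).

Let $a_1,\dots,a_y$ realize the first $y$ successive minima of $\Lambda$, and let $H$ be the subgroup $x^{a_1}=\dots=x^{a_y}=1$. If $P$ is isolated in $Y\cap H$, the theorems of Bézout and Minkowski give
$$\deg P\ll|a_1|\cdots|a_y|\ll(\det\Lambda)^{y/(y+1)}.$$
With (3.1) this bounds $\deg P$. By Northcott's theorem, it can happen for only finitely many terms.

So we may assume that $P$ lies on an irreducible curve $W\subset Y\cap H$. Choose an irreducible $W'$, maximal subject to $W\subset W'\subset Y$ and $\operatorname{def}W'\le\operatorname{def}W$. It is geodesic-optimal, so along a subsequence $\langle W'\rangle=PT$ for a fixed subtorus $T$. Since $W\subset P(T\cap H)$,
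$$\dim(T\cap H)\ge1+\operatorname{def}W\ge1+\dim T-\dim W'.$$

Let $\pi$ be the quotient by $T$, and let $y'=\dim\overline{\pi(Y)}$. The variety $W'$ lies in the fibre through $P$. By genericity, eventually $1\le\dim W'\le y-y'$. Hence $y'<y$ and
$$\operatorname{rank}\pi(P)\le\dim\pi(H)=n-y-\dim(T\cap H)\le(n-\dim T)-y'-1.$$
This contradicts the inductive hypothesis for $\overline{\pi(Y)}$. $\square$

## 4. Relations among the Core Holonomies

**4.1. A height inequality.** We need Jeon's height bound in a form which also applies to points of large height. The argument follows Habegger [12] and Jeon [15].

**Proposition 4.1.** *There is an open neighborhood $\Sigma$ of $z^0$ in $X(\mathbb C)$ such that, for all algebraic $P\in\Sigma$ and all nonzero vectors $s_i=(p_i,q_i)\in\mathbb Z^2$,*
$$h(P)\ll1+\sum_i\frac{h\big(M_i^{p_i}L_i^{q_i}(P)\big)}{|s_i|}.$$

*Proof.* Otherwise there is a sequence of pairs $(P,s)$, with $P\to z^0$, along which the right side is $o(h(P))$. In particular $h(P)\to\infty$. We may assume that $s_i/|s_i|\to e_i$ and that $P$ is generic in an irreducible variety $Y$. Then $z^0\in Y$ and $y=\dim Y\ge1$.

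By (2.1), the functions $e_i\cdot(u_i,v_i)$ are coordinates on $X$ near $z^0$. So $y$ of them, indexed by a set $I$, are coordinates on some small open subset of $Y$.

For large $R$, choose integer vectors $\varphi_i$ with $|\varphi_i-Re_i|\le1$ for $i\in I$. They define a homomorphism $\varphi$ to $\mathbb G_m^y$. The maps $\big(R^{-1}\varphi_i\cdot(u_i,v_i)\big)_{i\in I}$ converge to the coordinates just chosen, so their images contain a fixed ball. Thus every point of some open subset of $\mathbb G_m^y(\mathbb C)$ has $\gg R^y$ preimages in $Y$.

Theorem 3.1 gives $\liminf h(\varphi(P))/h(P)\gg R$. On the other hand, $|\varphi_i-Rs_i/|s_i||\le2$ eventually, and the seminorm property gives $\limsup h(\varphi(P))/h(P)\ll1$. Both constants are independent of $R$, which is a contradiction. $\square$

Taking $P=P_s$ recovers the theorem of [15]: for long $s$,
$$h(P_s)\ll1,\qquad h(t_i)\ll1/|s_i|.\tag{4.1}$$
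Theorem 3.2 therefore gives
$$\Pi(s)\ll\deg P_s\,(\log(3\deg P_s))^\kappa.\tag{4.2}$$

**4.2. Sequences of fillings.** In the next proposition, "near $z^0$" refers to a fixed neighborhood containing all the points $P_s$ of the subsequence.

**Proposition 4.2.** *Every sequence of tuples $s$ with $\min|s_i|\to\infty$ has a subsequence with the following properties. There are an irreducible variety $Y\subset X$ containing $z^0$ and all $P_s$, and a fixed collection of subsets of $\{1,\dots,k\}$, called circuits, such that:*

(1) *The circuits are exactly the minimal sets $E$ for which $(t_i)_{i\in E}$ is multiplicatively dependent.*

(2) *For each circuit $E$, a relation $\sum_{i\in E}\gamma_i\zeta_i=0$ with all $\gamma_i\in\mathbb Q^*$ holds on $Y$ near $z^0$. For $i,j\in E$, we have $s_j=A_{ij}s_i$ with a fixed $A_{ij}\in GL_2(\mathbb Q)$.*

(3) *If $\{i,j\}$ is a circuit, then $(u_j,v_j)=B(u_i,v_i)$ on $Y$ near $z^0$, with a fixed $B\in GL_2(\mathbb Q)$ of positive determinant.*

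(4) *If $I$ is a basis, meaning a maximal set containing no circuit, then $(\zeta_i)_{i\in I}$ are local coordinates on $Y$ at $P_s$.*

*Proof.* Pass to a subsequence for which $P_s$ is generic in an irreducible variety $Y$, of dimension $y$. Then $z^0\in Y$. Throughout, we discard finitely many terms when necessary.

Let $W$ be the space of rational linear forms in $u_1,v_1,\dots,u_k,v_k$ which vanish on $Y$ near $z^0$. Its integer points are the monomials in the $M_i,L_i$ that equal $1$ on $Y$. They define a subtorus of $\mathbb G_m^{2k}$ of dimension $2k-\dim W$. The projection of $Y$ to this subtorus has dimension $y$ and lies in no proper algebraic subgroup. By (4.1) and Lemma 3.4, the rank $r$ of $(t_1,\dots,t_k)$ satisfies
$$r\ge2k-\dim W-y.$$

Let $S$ be the rational span of $\zeta_1,\dots,\zeta_k$. Every form in $W+S$ gives a multiplicative relation at $P_s$, so $\dim(W+S)\le2k-r$. Hence
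$$\dim(W\cap S)\ge\dim W+k-(2k-r)\ge k-y.$$
But the $\zeta_i$ are coordinates on $X$ at $z^0$. So $W\cap S$ cuts out a smooth germ of codimension $\dim(W\cap S)$, and this germ contains that of $Y$. All these inequalities are therefore equalities. Thus $Y$ is smooth at $z^0$, it is cut out there by $W\cap S$, and
$$r=2k-\dim W-y.\tag{4.3}$$

Let $T\subset\mathbb C^k$ be the conormal space of $Y$ at $z^0$, in the basis $du_i$. Define the circuits to be the minimal supports of nonzero vectors of $T$. The vectors of $T$ supported in a given circuit form a complex line, and these lines span $T$.

Differentiation at $z^0$ sends $\sum(a_iu_i+b_iv_i)$ to $(a_i+b_i\tau_i)_i$. This map is injective on real forms, and it sends $W$ into $T$. The image of $W\cap S$ spans $T$ over $\mathbb C$. So $T$ is obtained from a subspace defined over $\mathbb Q$ by scaling the $i$-th coordinate by $p_i+q_i\tau_i$. It follows that each circuit $E$ supports a form $\sum_{i\in E}\gamma_i\zeta_i\in W$ with all $\gamma_i\in\mathbb Q^*$.

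Let $W_E\subset W$ consist of the forms involving only the cusps in $E$. Differentiation embeds $W_E\otimes\mathbb R$ in the complex line belonging to $E$. Hence, for $i\in E$, the map $W_E\to\mathbb Q^2$ taking the coefficients of $(u_i,v_i)$ is injective. Its image contains $s_i$ for every term of the sequence, and these vectors are not all parallel. So it is an isomorphism.

Composing these isomorphisms for $i,j\in E$ gives a fixed matrix $A\in GL_2(\mathbb Q)$ with $\gamma_js_j=\gamma_iAs_i$. If $m$ is an integer for which $mA$ and $mA^{-1}$ are integral, primitivity shows that $m\gamma_j/\gamma_i$ and $m\gamma_i/\gamma_j$ are integers. So $\gamma_i/\gamma_j$ is constant along a subsequence, and (2) follows.

The matrix $A$ represents multiplication by a complex number, from the basis $(1,\tau_i)$ to the basis $(1,\tau_j)$. Thus $\det A>0$. When $E=\{i,j\}$, the vanishing of $W_E$ gives (3), with $B=-(A^{\mathsf T})^{-1}$.

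We have also shown that $W\otimes\mathbb R$ maps onto $T$. So $\dim W=2(k-y)$, and (4.3) gives $r=y$.

Choose a form in $W_E$ which is not proportional to $\sum\gamma_i\zeta_i$. For each $i\in E$, its $i$-th pair of coefficients is not parallel to $s_i$. At $P_s$ it therefore gives a multiplicative relation among the $(t_i)_{i\in E}$, with all exponents nonzero. A basis $I$ has $y$ elements, and each $j\notin I$ lies in a circuit contained in $I\cup\{j\}$. So the $(t_i)_{i\in I}$ generate a group of rank $r=y$, and are independent. This proves (1).

Finally, $(du_i)_{i\in I}$ is a basis of the cotangent space of $Y$ at $z^0$. Since $P_s\to z^0$, applying (2.1) to the unit vectors $s_i/|s_i|$ gives (4). $\square$

**4.3. Proof of Theorem 1.3.** Take any sequence with $\min|s_i|\to\infty$ and apply Proposition 4.2. If $I$ is a basis, then $P_s$ is an isolated solution on $Y$ of the equations $M_i^{p_i}L_i^{q_i}=1$, $i\in I$. The same holds for its conjugates over a field of definition of $Y$. By Bézout's theorem,
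$$\deg P_s\ll\prod_{i\in I}|s_i|\le\Pi(s)$$
along the subsequence. Since the sequence was arbitrary, $\deg P_s\ll\Pi(s)$ for all long $s$. Together with (4.2) and Lemma 2.3, this proves (1).

If (2) failed, enumerate $GL_2(\mathbb Q)$. For each $\nu$, choose $s$ with $\min|s_i|\ge\nu$ which violates (2) when $\mathcal A$ consists of the first $\nu$ matrices. This sequence contradicts Proposition 4.2. The last assertion follows because no $t_i$ is a root of unity. $\square$

*Proof of Corollary 1.4.* There are only countably many hyperbolic 3-manifolds. So Theorem 2.4 and a diagonal argument show that those of volume at most $V$ are covered by finitely many manifolds and their long fillings.

For such a filling with $d(M_s)\le D$, choose a maximal independent family $(t_i)_{i\in I}$. By (4.2), $\prod_{i\in I}|s_i|\ll D(\log D)^\kappa$. This leaves $\ll D^2(\log D)^{2\kappa+k-1}$ choices for $(s_i)_{i\in I}$. By Theorem 1.3(2), each remaining slope has boundedly many choices.

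For the lower bound, the figure-eight knot complement has volume less than $2.03$, and so do its fillings. It has $\gg D^2$ long slopes with $d(M_s)\le D$. An isometry between two such fillings preserves their shortest geodesics, so it induces a symmetry of the knot complement. Hence each manifold occurs a bounded number of times. $\square$

## 5. The Linear Lower Bound

Suppose Theorem 1.2 is false. After renumbering the cusps, we obtain a sequence as in Proposition 4.2 with
$$N:=|s_1|=\max_i|s_i|,\qquad \deg P_s/N\to0.\tag{5.1}$$
In this section implied constants may depend on the sequence but not on the term, and $N$ is large. The symbol $\mathcal L$ stands for a fixed power of $\log N$, whose exponent may change between occurrences.

Write $s_1=(p,q)$, $t=t_1$ and $d=\deg t$. If $t$ were not a unit, then $h(t)\ge(\log2)/d$, contrary to (4.1) and (5.1). So $t$ is a unit. By (4.1) and Theorem 3.2, we also have $d\ge N^{1/2}$.

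**5.1. Reduction to a plane curve.** Choose a basis $I$ containing $1$. By (4.2) and (5.1), $|s_i|\le\mathcal L$ for $i\in I\setminus\{1\}$.

Each $j\notin I$ lies in a circuit contained in $I\cup\{j\}$, and the slopes in a circuit have comparable lengths. So this circuit either equals $\{1,j\}$ or avoids $1$. Let $I_1$ consist of $1$ and the indices $j$ of the first kind. Then $|s_j|\le\mathcal L$ for all $j\notin I_1$.

Let $Z$ be the irreducible component through $P_s$ of
$$Y\cap\{M_i^{p_i}L_i^{q_i}=1: i\in I\setminus\{1\}\}.$$
It is a curve, with local coordinate $\zeta_1$ at $P_s$. By Proposition 4.2, on $Z$ near $P_s$ we have
$$\zeta_j=2\pi\sqrt{-1}\quad(j\notin I_1),\qquad (u_j,v_j)=B_j(u_1,v_1)\quad(j\in I_1),\tag{5.2}$$
where the rational matrices $B_j$ are fixed and $\det B_j>0$.

These relations give monomial equations which hold on $Z$ and on all its Galois conjugates. Taking logarithms defines a subspace $U\subset U_0$, cut out by integer linear forms with coefficients bounded by $\mathcal L$. On each conjugate of $Z$, both $\mathrm{Log}$ and the derivative of the vector of arguments take values in $U$. By Theorem 2.2,
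$$\sum_v dx_v\wedge dy_v=\epsilon'\,d\mu_1\wedge d\lambda_1\ \text{ on }U,\qquad \epsilon'=\epsilon\sum_{j\in I_1}\det B_j\ne0.\tag{5.3}$$

Let $F\in\mathbb Z[M_1,L_1]$ be the polynomial, irreducible over $\mathbb Q$, which vanishes on $Z$. Apart from finitely many points, its zero set in $\mathbb G_m^2$ is the union of the projections of the conjugates of $Z$. Let $C$ be the normalization of this zero set; it may be disconnected. Let $D$ be the sum of the two partial degrees of $F$. Bézout's theorem gives $D\le\mathcal L$.

Put $(\alpha,\beta)=(p,q)/N$. Using local logarithms, define
$$f=a+\sqrt{-1}\,\theta=\alpha u_1+\beta v_1,\qquad g=b+\sqrt{-1}\,\psi=-\beta u_1+\alpha v_1.$$
The real functions $a,b$ and the forms $d\theta,d\psi$ are globally defined, and
$$|M_1^iL_1^j|=\exp\big((\alpha i+\beta j)a+(-\beta i+\alpha j)b\big).\tag{5.4}$$
By a *conjugate point* we mean one of the $d$ Galois conjugates of $(t^{-q},t^p)$. At the conjugate point given by $\sigma$, we have $a=0$ and $b=b_\sigma:=N\log|t^\sigma|$.

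Let $H$ be the difference between the largest and smallest values of $-\beta i+\alpha j$ on the Newton polygon of $F$.

**Lemma 5.1.** *We have $H\asymp D$. Neither $M_1$ nor $L_1$ is constant on a component of $C$.*

*Proof.* Let $s'=(p',q')$ be any primitive vector. Apply Proposition 4.1 to algebraic points $P\in Z\cap\Sigma$. Use the vector $s_j$ for $j\notin I_1$, and a nonzero integral multiple of $(B_j^{\mathsf T})^{-1}s'$ for $j\in I_1$. By (5.2),
$$h(M_1(P))+h(L_1(P))\ll1+h\big(M_1^{p'}L_1^{q'}(P)\big)/|s'|.$$

The nonempty open set $Z\cap\Sigma$ contains points of arbitrarily large height. On a curve, the heights of rational functions are asymptotically proportional to their degrees. Hence
$$\deg(M_1^{p'}L_1^{q'})\gg|s'|\,(\deg M_1+\deg L_1)$$
on $Z$. This inequality passes to the image of $Z$ and to its conjugates.

Taking $s'=(1,0)$ and $(0,1)$ gives the second assertion. For $s'=(p,q)$ the degree on $C$ is $NH$, so $H\gg D$. The bound $H\ll D$ is clear. $\square$

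**Lemma 5.2.** *At every conjugate point, $|b_\sigma|\le\mathcal L$.*

*Proof.* Let $\xi=\mathrm{Log}\,P_s^\sigma\in U$. If the component $(x_v,y_v)$ of $\xi$ has norm at most $4\log N$, put $\Lambda_v=\{0\}$. Otherwise the equation $z_v+z'_v=1$ places this component within $O(N^{-2})$ of one of the lines $x=0$, $y=0$, $x=y$. In that case let $\Lambda_v$ be this line. Put
$$U'=\{\xi'\in U:(x_v',y_v')\in\Lambda_v\text{ for all }v\}.$$
This space is cut out by boundedly many integer forms with coefficients bounded by $\mathcal L$. Each of them is $O(\log N)$ at $\xi$.

Suppose $\mu_1$ and $\lambda_1$ vanish on $U'$. By Cramer's rule, they are linear combinations of these forms with coefficients bounded by $\mathcal L$, and the lemma follows.

Otherwise Cramer's rule gives an integer vector $\xi'\in U'$ with $|\xi'|\le\mathcal L$ and $(\mu_1',\lambda_1')\ne0$. Evaluating (5.3) on $\xi,\xi'$ yields
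$$|p\mu_1'+q\lambda_1'|\cdot\big|\log|t^\sigma|\big|\le\mathcal LN^{-2}.$$
The first factor is a nonzero integer, because $(p,q)$ is primitive and $N>|\xi'|$. So $|b_\sigma|\le1$. $\square$

**5.2. The amoeba and a second moment.** The *amoeba* of $C$ is its image under $(a,b)$. This is a rotation of its image under $(\mu_1,\lambda_1)$.

**Lemma 5.3.** *The amoeba of $C$ has area $\ll1$.*

*Proof.* The set $\{(\log|z|,\log|1-z|)\}$ consists of a bounded part and three exponentially thin ends. So it lies in a fixed semialgebraic set $\mathcal B\subset\mathbb R^2$ of finite area. Put
$$\Theta=\{\xi\in U:(x_v,y_v)\in\mathcal B\text{ for all }v\},$$
and let $\Theta'$ be its projection to the $(\mu_1,\lambda_1)$-plane. It suffices to bound the area of $\Theta'$.

As $U$ ranges over all linear subspaces of $\mathbb R^{2k+2n}$, these sets form one semialgebraic family. By definable choice and uniform finiteness [10], there are sections $\Theta'\to\Theta$ which also form one semialgebraic family. Their components $\xi_v:\Theta'\to\mathcal B$ have a bounded number of isolated points in each fibre, uniformly in $U$.

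Outside a set of measure zero, $\Theta'$ is open and the section is $C^1$. There (5.3) gives $\sum_v\operatorname{Jac}\xi_v=\epsilon'$. A point where $\operatorname{Jac}\xi_v\ne0$ is isolated in its fibre. So the area formula gives
$$|\epsilon'|\operatorname{area}\Theta'\le\sum_v\int_{\Theta'}|\operatorname{Jac}\xi_v|\ll\operatorname{area}\mathcal B.\qquad\square$$

Let $\Gamma=\{a=0\}\subset C$.

**Proposition 5.4.** $\displaystyle\int_\Gamma(1+b^2)\,|d\theta|\ll D.$

*Proof.* At each puncture of $C$, the vector $(\operatorname{ord}M_1,\operatorname{ord}L_1)$ is nonzero and shorter than $(p,q)$. So it is parallel to neither $(p,q)$ nor $(-q,p)$. Thus $a$ and $b$ are harmonic functions with a logarithmic singularity at every puncture. In particular they are proper.

The absolute values of the residues of $df$ and $dg$ sum to $O(D)$. By the residue theorem, for every $T$,
$$\int_{a=T}|d\theta|\ll D,\qquad \int_{b=T}|d\psi|\ll D.\tag{5.5}$$

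Next consider the closed form
$$\eta=b\,d\theta-a\,d\psi=\log|L_1|\,d\arg M_1-\log|M_1|\,d\arg L_1.$$
It is exact, as in the one-cusped case [6]. Indeed, on a conjugate of $Z$, (5.3) gives
$$-\epsilon'\eta=\sum_v\big(\log|z_v|\,d\arg(1-z_v)-\log|1-z_v|\,d\arg z_v\big)=d\sum_v\mathcal D(z_v),$$
where $\mathcal D$ is the Bloch–Wigner dilogarithm. After a homotopy, some multiple of any loop in $C$ lifts to a conjugate of $Z$. So all periods of $\eta$ vanish.

Let $T>0$ be generic, and let $w(T)$ be the measure of the slice $b=T$ of the amoeba. Choose $a_0>0$ with $(a_0,T)$ outside the amoeba. The compact region $\{0\le a\le a_0,\ b\ge T\}\subset C$ has boundary $\gamma_1-\gamma_0+\gamma_2$, where
$$\gamma_0=\{a=0,\ b\ge T\},\qquad\gamma_1=\{a=a_0,\ b\ge T\},\qquad\gamma_2\subset\{b=T\}.$$
Here $\gamma_0$ and $\gamma_1$ are oriented so that $d\theta\ge0$.

By the choice of $a_0$, the chain $\gamma_1$ is closed, so $\int_{\gamma_1}\eta=0$. Stokes' theorem for $\eta-T\,d\theta$, followed by (5.5), gives
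$$\int_{\gamma_0}(b-T)\,d\theta=-T\int_{\gamma_1}d\theta-\int_{\gamma_2}a\,d\psi\le a_0\int_{b=T}|d\psi|\ll a_0D.$$
The infimum of the admissible $a_0$ is at most $w(T)$. Integrating over $T$ and using Lemma 5.3, we get
$$\int_{\Gamma\cap\{b>0\}}b^2\,|d\theta|\ll D\int_0^\infty w(T)\,dT\ll D.$$
Replacing $(f,g)$ by $(-f,-g)$ treats $b<0$, and (5.5) bounds $\int_\Gamma|d\theta|$. $\square$

**5.3. Distribution of the conjugates.** We now compare the conjugate points with the measure $|d\theta|/H$ on $\Gamma$. The use of auxiliary polynomials for such a purpose is in the spirit of Mignotte [19].

For $1\le R\le N^{1/4}$, let $\mathcal M_R$ be the set of monomials $M_1^iL_1^j$ with
$$|\alpha i+\beta j|\le R,\qquad|-\beta i+\alpha j|<H/2.$$
Its cardinality $m$ satisfies $RH\ll m\le N$. The lower bound holds because a centrally symmetric convex set of area $A$ contains $\gg A$ lattice points.

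**Lemma 5.5.** *Let $\mathcal S$ be a set of conjugate points, let $K\ge1$, and let $\chi_1,\dots,\chi_J$ be functions on $\mathcal S$ of absolute value at most $1$. Suppose that each monomial in $\mathcal M_R$ is within $e^{-K}$, on $\mathcal S$, of a linear combination of the $\chi_j$ with coefficients of absolute value at most $e^K$. Then*
$$\frac{|\mathcal S|}d\ll\frac J{RH}+\frac{\mathcal L}K.$$

*Proof.* We may assume $J\le m/4$. Put $Q=\lceil(3me^{2K})^{4J/m}\rceil$, so that
$$(Q+1)^m>(3mQe^{2K})^{2J}.$$

Consider the combinations of $\mathcal M_R$ with coefficients in $\{0,\dots,Q\}$. In the resulting approximation to each of them, the coefficient of $\chi_j$ has absolute value at most $mQe^K$. By the pigeonhole principle, there are two combinations for which all $J$ coefficients agree to within $2e^{-K}$. Their difference $\Psi$ is a nonzero integer Laurent polynomial with
$$|\Psi|\le2mQe^{-K}\quad\text{on }\mathcal S.$$
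By (5.4) and Lemma 5.2, $|\Psi|\le mQe^{\mathcal L}$ at every conjugate point.

The form $-\beta i+\alpha j$ varies by less than $H$ on the support of $\Psi$. So $F$ does not divide $\Psi$, and the two are coprime. They have $\ll D(R+H)\le\mathcal LN^{1/4}$ common zeros, which is fewer than $d$. Hence $\Psi(t^{-q},t^p)\ne0$.

This number is an algebraic integer, since $t$ is a unit. Its norm has absolute value at least $1$, so
$$K|\mathcal S|\le d\big(\log(2mQ)+\mathcal L\big)\ll d\,(KJ/m+\mathcal L).\qquad\square$$

**Proposition 5.6.** $\displaystyle\frac1d\sum_\sigma b_\sigma^2\ll1.$

*Proof.* Write $u,v$ for $u_1,v_1$, taken modulo $2\pi\sqrt{-1}$. Put $\delta=N^{-1/100}$ and $r=\delta^2$.

Regard $F$ as a polynomial in $L_1$. Let $\mathcal E_u$ consist of the values of $u$ at which its leading coefficient, constant coefficient or discriminant vanishes, together with those over which $df$ has a zero. Define $\mathcal E_v$ symmetrically. By Bézout's theorem, both sets have $\ll D^2$ elements.

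**Case 1.** *Conjugate points whose coordinate $u_0$ has distance at least $\delta$ from $\mathcal E_u$.*

Over $|u-u_0|<\delta$, the branch of $C$ through such a point is a graph $v=v(u)$. Denote its part over $|u-u_0|<\rho$ by $\Delta(\rho)$.

On this branch the functions $e^v$ and $f'=df/du$ have no zeros. They are rational functions of degree $\ll D^2$ on $C$, so each is constant or takes every value $\ll D^2$ times. The image of the logarithm of either function therefore contains no disc of radius larger than $O(D^2)$. By Bloch's theorem,
$$|v'|,\ |f''/f'|\le\mathcal L/\delta\quad\text{on }\Delta(\delta/2).$$
Thus on $\Delta(2r)$ the function $b$ varies by $o(1)$, and $f'=(1+o(1))f'(u_0)$.

Let $\ell=\int_{\Gamma\cap\Delta(r/2)}|d\theta|$. The curve $\Gamma$ joins the centre of $\Delta(r/2)$ to its boundary, and $|d\theta|=|f'|\,|du|$ along it. So $\ell\gg r|f'(u_0)|$, and hence $|a|\ll\ell$ on $\Delta(2r)$.

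Take $R=N^{1/4}$. By (5.4), the monomials of $\mathcal M_R$ are bounded on $\Delta(2r)$ by $e^K$, where $K=C_0R\ell+R^{1/2}$ for a suitable constant $C_0$. Expand them in powers of $(u-u_0)/(2r)$ and keep $J=\lceil4K\rceil$ terms. The coefficients are bounded by $e^K$, and the error on $\Delta(r)$ is at most $e^K2^{1-J}\le e^{-K}$. By Lemma 5.5, the proportion of conjugate points in $\Delta(r)$ is
$$\ll\ell/H+\mathcal LN^{-1/8}.$$

Choose a maximal family of points of Case 1 whose discs $\Delta(r/2)$ are disjoint in $C$. The corresponding discs $\Delta(r)$ cover all points of Case 1. All these discs lie in the part of $C$ where $|\operatorname{Re}u|\le\mathcal L$, which has area at most $\mathcal L$ in the metric $|du|$. So there are at most $\mathcal Lr^{-2}=\mathcal LN^{1/25}$ of them.

The contribution of Case 1 to the mean square is therefore
$$\ll\frac1H\int_\Gamma(1+b^2)\,|d\theta|+\mathcal LN^{1/25-1/8}\ll1,$$
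by Lemmas 5.1 and 5.2 and Proposition 5.4. The same argument treats the points whose $v$-coordinate has distance at least $\delta$ from $\mathcal E_v$.

**Case 2.** *The remaining conjugate points.*

They are covered by at most $\mathcal L$ bidiscs of radius $2\delta$ in $(u,v)$, each centred at a conjugate point. Take $R=\delta^{-3/2}$. On the doubled bidisc we have $|a|\le6\delta$ and $|b|\le\mathcal L$. So the monomials of $\mathcal M_R$ are bounded there by $e^K$, with $K=7\delta^{-1/2}$.

Truncate their Taylor series at order $\lceil4K\rceil$ in each variable. The hypothesis of Lemma 5.5 then holds with $J\ll\delta^{-1}$. So each bidisc contains a proportion at most $\mathcal L\delta^{1/2}$ of the conjugate points. By Lemma 5.2, Case 2 contributes at most $\mathcal L\delta^{1/2}=o(1)$. $\square$

**5.4. Proofs of Theorems 1.2 and 1.1.** Theorem 1.5 and Proposition 5.6 give
$$\frac1{1200\,d}\le\sum_\sigma(\log|t^\sigma|)^2=\frac1{N^2}\sum_\sigma b_\sigma^2\ll\frac d{N^2}.$$
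So $\deg P_s\ge d\gg N$, which contradicts (5.1). This proves Theorem 1.2.

If Theorem 1.1 failed, there would be distinct manifolds of volume at most $V$ along which the product of the degree and $\mathrm{sys}^{1/2}$ tends to $0$. By Theorem 2.4, we may take them to be long fillings $M_s$ of one manifold. Since $\mathrm{sys}(M_s)\asymp(\max|s_i|)^{-2}$, this contradicts Theorem 1.2. $\square$

## 6. Final Comments

(1) Theorems 1.1 and 1.2 are sharp, but we have not removed the logarithm from Theorem 1.3. We expect the following.

**Conjecture 1.** *For long $s$, we have $d(M_s)\asymp\Pi(s)$.*

Theorems 1.2 and 1.3 prove this whenever $\Pi(s)\asymp\max|s_i|$, in particular whenever the $t_i$ generate a group of rank one. In general it would follow from Theorem 1.3 and the higher-dimensional Lehmer conjecture of Amoroso and David [1], which allows $\kappa=0$ in (4.2).

(2) Our proofs pass to subsequences, so they give no explicit value for $c(V)$. It would be interesting to know how fast $c(V)$ must decay.

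## 7. Proof of Theorem 1.5

We begin with the capacity estimate. It replaces the theorem of Dubinin used in [8].

**Lemma 7.1.** *Let $\beta_1,\dots,\beta_m\in\mathbb C^*$ and $S=\sum_j(\log^+|\beta_j|)^2$. The union $\mathcal K$ of the segments $[0,\beta_j]$ satisfies*
$$2\pi\log\operatorname{cap}\mathcal K\le12S-\frac{\pi^2}{24m}.$$

*Proof.* Use the coordinates $y=\log|z|$ and $\theta=\arg z$. Put $y_j=\log^+|\beta_j|$, and let $\rho_j(\theta)$ be the distance from $\theta$ to $\arg\beta_j$ in $\mathbb R/2\pi\mathbb Z$. The function
$$\phi(\theta)=\max_j\big(y_j-\rho_j(\theta)/6\big)$$
is $\frac16$-Lipschitz. The compact star-shaped set $\mathcal K'=\{y\le\phi(\theta)\}\cup\{0\}$ contains $\mathcal K$. Put $\gamma=\log\operatorname{cap}\mathcal K'$.

On $\{y\ge\phi(\theta)\}$, define the Lipschitz function
$$G=\operatorname{sign}(\phi)\,\big(|\phi|-(y-\phi)/6\big)^+.$$
It equals $\phi$ on the boundary. It is nonzero on a set of area $6\int|\phi|$, where $|\nabla G|^2\le\frac1{36}\big(1+\frac{49}{36}\big)\le\frac1{12}$ almost everywhere.

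The function $y-G$ vanishes on the boundary. For large $T$, its Dirichlet integral over $\{\phi<y<T\}$ is
$$2\pi T+\int\phi+\iint|\nabla G|^2\le2\pi T+\int\phi+\frac12\int|\phi|.$$

Let $g=y-\gamma+O(e^{-y})$ be the Green function of the complement of $\mathcal K'$. Write $y-G=g+(y-G-g)$ and apply Green's formula. This shows that the same integral is at least $2\pi(T-\gamma)+4\pi\gamma+o(1)$. Therefore
$$2\pi\gamma\le\int\phi+\frac12\int|\phi|=\frac12\int\phi+\int\phi^+.\tag{7.1}$$

We have $\int\phi^+\le\sum_j\int(y_j-\rho_j/6)^+\le6S$. Also
$$\phi\le-\frac1{12}\min_j\rho_j+\sum_j\big(y_j-\rho_j/12\big)^+.$$
The integral of $\min_j\rho_j$ is a quarter of the sum of the squared gaps between consecutive arguments, so it is at least $\pi^2/m$. Hence $\int\phi\le12S-\pi^2/(12m)$. Substituting in (7.1) proves the lemma. $\square$

*Proof of Theorem 1.5.* Write $S(\alpha)=\sum_j(\log^+|\alpha_j|)^2$. We use induction on $d$. If $\alpha^2$ has degree $d/2$, then $S(\alpha^2)=2S(\alpha)$, and the result for $\alpha^2$ gives the result for $\alpha$. So assume that $\alpha^2$ has degree $d$.

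By Dimitrov [8, Proposition 2.2], the series
$$\Phi(z)=\sqrt{\prod_j(1-\alpha_j^2/z)(1-\alpha_j^4/z)}$$
lies in $\mathbb Z[[1/z]]$. If it were rational, each of the distinct numbers $\alpha_j^2$ would be one of the $\alpha_i^4$. Then $h(\alpha^2)=h(\alpha^4)$, and $\alpha$ would be a root of unity. So $\Phi$ is not rational.

Let $\mathcal K$ be the union of the $2d$ segments $[0,\alpha_j^2]$ and $[0,\alpha_j^4]$. Its complement in the Riemann sphere is simply connected, so $\Phi$ continues holomorphically to it. By Pólya's theorem (see [8, §4]), an integer series which continues to the connected complement of a compact set of capacity less than $1$ is rational. Hence $\operatorname{cap}\mathcal K\ge1$.

Lemma 7.1, with $m=2d$ and $S=20S(\alpha)$, now gives
$$S(\alpha)\ge\frac{\pi^2}{11520\,d}>\frac1{1200\,d}.\qquad\square$$
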